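\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\bE}{\overline{E}}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{A power law for the Favard length of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

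\begin{abstract}
Let $F$ be a planar self-similar set of dimension one which satisfies the open set condition and does not lie in a line. We prove that the Favard length of its $\ep$-parallel set is at most $C(\log 1/\ep)^{-p}$, for some $p>0$, in two situations. In the first, the generating maps share one linear part, and their number and translations are arbitrary. This settles the power law problem for Buffon's needle in the class studied by Bond and Volberg. In the second, the ratios are arbitrary and the orthogonal parts generate a Diophantine rotation. The proof follows an energy density of the projections along the extension of the shift by the orthogonal group.
\end{abstract}

\maketitle

\section{Introduction}

The Favard length $\Fav(Z)$ of a planar set is the mean length of its orthogonal projections. Up to a constant, it is the probability that Buffon's needle hits $Z$. If $F$ is a self-similar set of dimension one which satisfies the open set condition and does not lie in a line, then $\Fav(F)=0$ by Besicovitch's theorem. Hence the Favard length of the parallel sets $F(\ep)$ tends to zero, and one asks how fast. Put $N=\log(1/\ep)$. Mattila \cite{Mat90} showed that the decay is never faster than $1/N$, and Peres and Solomyak \cite{PS02} gave the first quantitative upper bound.

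Most later work concerns sets generated by $L$ homotheties of ratio $1/L$. Nazarov, Peres and Volberg \cite{NPV10} proved a \emph{power law} $\Fav(F(\ep))\le CN^{-p}$ for the four-corner set. Power laws followed for product sets with a tiling direction \cite{LZ10}, for the one-dimensional Sierpi\'nski gasket \cite{BV10}, and for $L=4$ \cite{BLV14}. For rational product sets with few digits, \cite{BLV14} and \cite{LM22} give a power law or a slightly weaker bound, depending on the arithmetic of the digits. For general digits the best bound known to us is $\exp(-c\sqrt{\log N})$, due to Bond and Volberg \cite{BV12}. Whether a power law always holds is the main question left open by these papers; see the survey \cite{Lab15}. For sets with rotations we know only of slower rates: that of Ero\u{g}lu \cite{Ero07} for a subclass, and those supplied by quantitative versions of Besicovitch's theorem \cite{Tao09,Dab24}.

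We prove the power law whenever the generating maps have a common linear part, with no condition on the number or the arithmetic of the digits. We also prove it for arbitrary ratios when the orthogonal parts generate a Diophantine rotation (Theorem \ref{thm:power}). Two limitations should be stated. Our exponent is not explicit, so it does not improve the known exponents for particular sets. And systems with unequal linear parts and without a Diophantine rotation are not covered.

For a Diophantine rotation we use the extended shift from the work of Bohl and Z\"ahle \cite{BZ11} on curvature-direction measures. They attach to $F$ a local density which depends on a direction and is covariant under the generating maps. They follow it along the extension of the shift by the group of orthogonal parts, and return to the global object by uniform integrability. We work with an analogous quantity
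\[
E(R,\theta)\approx\int_{t\asymp R}|\hmu(t\theta)|^2\,dt ,
\]
the energy in one frequency band of the projection of the natural measure $\mu$ in direction $\theta$. Unlike curvature, energy is not locally determined, because distant cylinders may have overlapping projections. Our first step is to show that their interaction is negligible for most directions, with a power saving (Proposition \ref{prop:orth}). This gives an approximate renewal inequality for $E$ along the extended shift, and it also supplies an analogue of the uniform integrability.

We then show that, outside a polynomially small set of directions, the average of $E$ over many scales has a polynomial lower bound (Theorem \ref{thm:energy}). With a Diophantine rotation this follows from a quantitative ergodic theorem. With a common linear part, $\hmu$ splits into a coarse and a fine product, as in \cite{NPV10}. The known obstacle is that the fine product can be very small on a fairly large set \cite{BV12,BLV14}. We make no attempt to shrink that set. Instead we show that, on most rays, it misses a fixed proportion of the mass of the coarse product. The renewal inequality is what allows us to use a short coarse product, for which such a concentration estimate is available.

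On the other hand, a long projection forces the total energy to be small (Proposition \ref{prop:upper}). Playing these two facts against each other is the strategy of \cite{NPV10}, although we replace their combinatorial lemmas by an argument which tolerates rotations. The paper ends with three families of examples.

\section{Basic notions}

\subsection{Self-similar sets, sections, and the natural measure}

Let $S_j(x)=A_jx+b_j$, $j=1,\dots,L$, be contracting similarities of $\R^2$, where $A_j=r_jg_j$ with $g_j\in O(2)$. Let $F$ be their attractor. Throughout the paper we suppose that
\[
\sum_j r_j=1,\qquad\text{the open set condition holds,}\qquad F\text{ does not lie in a line.}
\]
We place the origin in $F$ and put $r_*=\min r_j$ and $q=\max r_j$. Positive constants $c,C$ depend only on the system and may change from line to line.

For a finite word $w$ write $S_w=S_{w_1}\circ\dots\circ S_{w_n}$, $S_w(x)=A_wx+b_w$, $A_w=r_wg_w$ and $F_w=S_wF$. Thus $b_w\in F_w$. The \emph{natural measure} is the probability measure $\mu=\sum_jr_jS_j\mu$, and we put $\mu_w=r_wS_w\mu$. By \cite{Hut81}, $\mu$ is the normalized length measure on $F$, and $\mu(B(x,d))\le Cd$.

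An \emph{$\ell$-section} is a finite set $\W$ of words such that every infinite word has exactly one prefix in $\W$, and $r_*\ell\le r_w\le\ell$ for all $w\in\W$. Then $\mu=\sum_{w\in\W}\mu_w$. The single letters form a $1$-section. For $\ell<1$, the minimal words with $r_w\le\ell$ form an $\ell$-section, denoted by $\W(\ell)$. For every $\ell$-section,
\begin{equation}\label{eq:count}
\#\{w\in\W:F_w\cap B(x,d)\ne\emptyset\}\le Cd/\ell\qquad(d\ge\ell).
\end{equation}
There is also a $\gamma>0$ such that, for $w\in\W$ and $\eta>0$,
\begin{equation}\label{eq:boundary}
\mu_w\Big\{x:\dist\Big(x,\bigcup_{w'\in\W\setminus\{w\}}F_{w'}\Big)\le\eta\ell\Big\}\le C\eta^\gamma r_w .
\end{equation}
Indeed, by \cite{Sch94} the open set $O$ can be chosen so that $F_u\subset O$ for some word $u$. Points of $F_{vu}$ have distance at least $cr_v$ from $O^c$. The probability that none of the first $k$ blocks of length $|u|$ equals $u$ is $(1-r_u)^k$. Hence $\mu\{\dist(\cdot,O^c)\le\eta\}\le C\eta^\gamma$, and \eqref{eq:boundary} follows since $S_wO\cap F_{w'}=\emptyset$.

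The angle of $g_w$ is a combination of $L$ fixed angles with integer coefficients of size at most $|w|$. Therefore
\begin{equation}\label{eq:types}
\#\{A_w:|w|\le n\}\le Cn^{2L}.
\end{equation}

Finally, $F$ is purely unrectifiable \cite{Mat82}. (If a $C^1$ curve had positive measure, blowing up cylinders at a density point would show that $\mu$ is carried by a line.) By Besicovitch's theorem \cite[Chapter 18]{Mat95}, almost all projections of $F$ have length zero.

\subsection{Projections and energy densities}

Let $\m$, also written $d\theta$, be the uniform probability measure on $S^1$. Put $\pi_\theta x=x\cdot\theta$ and $\Fav(Z)=\int|\pi_\theta Z|\,d\theta$. We write $\e(t)=e^{2\pi it}$ and $\widehat\lambda(\xi)=\int\e(-\xi\cdot x)\,d\lambda(x)$. Inside the cylinder $F_w$, the direction $\theta$ is seen as
\[
\theta_w:=g_w^{-1}\theta .
\]
Fix a smooth function $0\le\chi\le1$ which is supported in $(1/2,4/r_*)$ and equals $1$ on $[1,2/r_*]$.

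\begin{defn}
For finite signed measures $\lambda,\lambda'$ on $\R^2$ put
\[
\langle\lambda,\lambda'\rangle_{R,\theta}=\int\chi(t/R)\,\widehat\lambda(t\theta)\,\overline{\widehat{\lambda'}(t\theta)}\,dt ,
\]
and let $\|\cdot\|_{R,\theta}$ be the associated seminorm. The \emph{energy density} of $F$ is $E(R,\theta)=\|\mu\|_{R,\theta}^2$. We write $\bE=\min(E,1)$.
\end{defn}

Since $\widehat{\mu_w}(t\theta)=r_w\e(-tb_w\cdot\theta)\hmu(r_wt\theta_w)$, the energy density is covariant:
\begin{equation}\label{eq:cov}
\|\mu_w\|_{R,\theta}^2=r_wE(r_wR,\theta_w).
\end{equation}
Suppose that a signed measure $\lambda$ satisfies $\pi_\theta|\lambda|(I)\le K|I|$ for all intervals with $|I|\ge h$. Majorizing $1_{[-R,R]}$ by a smooth bump gives
\begin{equation}\label{eq:L2}
\int_{-R}^R|\widehat\lambda(t\theta)|^2dt\le C\iint\frac{R\,d|\lambda|(x)\,d|\lambda|(y)}{(1+R|\pi_\theta(x-y)|)^2}\le CK(1+Rh)\,|\lambda|(\R^2).
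\end{equation}

\subsection{Flattening}

The same argument in the plane gives $\int_{|\xi|\le T}|\hmu|^2\le CT$ for $T\ge1$. We need a gain for the fourth power. Estimates of this kind are known in greater generality \cite{Tsu15,Kha23}. We include a proof by the Erd\H{o}s--Kahane counting argument.

\begin{lem}\label{lem:flat}
There is a $c>0$ such that $\int_{|\xi|\le T}|\hmu(\xi)|^4\,d\xi\le CT^{1-c}$ for all $T\ge1$.
\end{lem}

\begin{proof}
Let $V$ be the set of vectors $b_u-b_{u'}$ with $|u|=|u'|$ and $A_u=A_{u'}$. Then $A_jV\subset V$. Different words give different maps, so $V\neq\{0\}$ by \eqref{eq:types}. Suppose that $V$ spans only a line. All $A_j$ preserve this line, so they commute, and $b_{ij}-b_{ji}\in V$. The maps induced by the $S_j$ on the quotient of $\R^2$ by the line then commute and have a common fixed point. This puts $F$ in a line, which is excluded.

Thus $V$ spans $\R^2$. Choose such pairs $u,u'$ and $v,v'$ with $b_u-b_{u'}$ and $A_u(b_v-b_{v'})$ linearly independent. The words $uv,u'v,uv'$ have equal length, equal linear parts and non-collinear translations. Passing to an iterate of the system, we may assume that they are the letters $1,2,3$. Put
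\[
h(\xi)=1-3r_1+r_1\Big|\sum_{j\le3}\e(\xi\cdot b_j)\Big| .
\]
This function is periodic under a lattice $\Lambda$, and $0\le h\le1$, with $h=1$ only on $\Lambda$. Group the first three terms of $\hmu=\sum\widehat{\mu_j}$ and apply H\"older's inequality. For $p>1$ this yields
\[
|\hmu(\xi)|^p\le h(\xi)^{p-1}\sum_jr_j|\hmu(A_j^{\mathsf T}\xi)|^p .
\]
By iteration, for $T\ge2$,
\[
|\hmu(\xi)|^p\le\sum_{w\in\W(1/T)}r_w\prod_{0\le i<|w|}h(\xi_i)^{p-1},\qquad\xi_i=A_{w_1\dots w_i}^{\mathsf T}\xi .
\]

Fix $w$, of length $n\le C\log T$, and let $|\xi|\le T$. Let $k_i\in\Lambda$ be nearest to $\xi_i$, and call $i$ \emph{bad} if $|\xi_i-k_i|>\rho$. There are at most $C$ possibilities for $k_{n-1}$. Given $k_{i+1}$, there are at most $C'$ possibilities for $k_i$, with $C'$ independent of $\rho$. If $\rho$ is a small constant and neither $i$ nor $i+1$ is bad, there is at most one. Moreover, $k_0$ confines $\xi$ to a set of bounded area. Each bad index contributes a factor at most $\eta=\sup\{h(\xi)^{p-1}:\dist(\xi,\Lambda)\ge\rho\}$. Summing over the possible sets of bad indices gives
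\[
\int_{|\xi|\le T}\prod_{i<n}h(\xi_i)^{p-1}d\xi\le C(1+C'^2\eta)^n .
\]
As $\eta\to0$ for $p\to\infty$, there is a $p>4$ with $\int_{|\xi|\le T}|\hmu|^p\le CT^{1/2}$. Interpolation with the $L^2$ bound finishes the proof.
\end{proof}

\section{Favard length of self-similar sets}

\subsection{Almost orthogonality of cylinders}

The next estimate takes the place of locality. As in Kaufman's treatment of nonlinear images \cite{Kau84}, we pass to smaller cylinders on which the problem becomes linear.

\begin{prop}\label{prop:orth}
Let $\W$ be an $\ell$-section, $0<\ell\le1$. Let $T\ge2$ and $R=T/\ell$. Then
\[
X(\theta):=\sum_{w\ne w'\in\W}\big|\langle\mu_w,\mu_{w'}\rangle_{R,\theta}\big|
\qquad\text{satisfies}\qquad\int\min(X,1)\,d\theta\le C(\log R)^{2L}\,T^{-c}.
\]
\end{prop}

\begin{proof}
We may assume that $T$ is large. Put $U=T^\kappa$ with $\kappa=\gamma/(8+8\gamma)$, and $s=U/R$. Then $\W(s)$ refines $\W$. So $X$ is at most the sum of $|\langle\mu_v,\mu_{v'}\rangle_{R,\theta}|$ over the pairs $v,v'\in\W(s)$ with different prefixes in $\W$. Write $d=|b_v-b_{v'}|$.

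\emph{Near pairs: $d\le U^3s$.} Here $F_v$ lies within $C(U^4/T)\ell$ of another cylinder of $\W$. By \eqref{eq:boundary}, such $v$ have total mass at most $C(U^4/T)^\gamma$. By \eqref{eq:count}, each has at most $CU^3$ partners $v'$. Each term is at most $CRr_vr_{v'}\le CUr_v$. So the near pairs contribute at most $CU^4(U^4/T)^\gamma=CT^{-\gamma/2}$, for every $\theta$.

\emph{Exceptional directions.} By Lemma \ref{lem:flat} and polar coordinates, the function
\[
\Phi(\theta)=\int_{r_*U/2}^{4U/r_*}|\hmu(t\theta)|^4dt
\]
has integral at most $CU^{-4c_0}$, for some $0<c_0<1$. Let $\mathcal X$ be the set of $\theta$ such that $\Phi(\theta_v)>U^{-2c_0}$ for some $v\in\W(s)$. By \eqref{eq:types}, $\m(\mathcal X)\le C(\log R)^{2L}U^{-2c_0}$.

\emph{Far pairs: $d>U^3s$.} We have
\[
\langle\mu_v,\mu_{v'}\rangle_{R,\theta}=\frac{r_vr_{v'}}s\,h_\theta(y(\theta)),\qquad y(\theta)=\frac{(b_v-b_{v'})\cdot\theta}s,
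\]
where
\[
h_\theta(y)=\int\chi(\tau/U)\,\e(-\tau y)\,\hmu\Big(\frac{r_v}s\tau\theta_v\Big)\,\overline{\hmu\Big(\frac{r_{v'}}s\tau\theta_{v'}\Big)}\,d\tau .
\]
Put $Y=4\diam F$. The functions $h_\theta$ have three properties.
\begin{enumerate}
\item $|h_\theta(y)|\le CU^{-1}y^{-2}$ for $|y|\ge Y$. Indeed, $h_\theta$ is the convolution of $U\widehat\chi(U\,\cdot)$ with a probability measure on $[-Y/2,Y/2]$.
\item $|h_\theta(y)-h_{\theta'}(y)|\le CU^2|\theta-\theta'|$, because $\hmu$ is Lipschitz.
\item $\|h_\theta\|_{L^2(\R)}\le CU^{-c_0}$ for $\theta\notin\mathcal X$, by Plancherel and Cauchy--Schwarz.
\end{enumerate}
Since $\m\{|y(\theta)|\le z\}\le Czs/d$ for all $z>0$, property (1) gives
\[
\int_{|y(\theta)|>Y}|h_\theta(y(\theta))|\,d\theta\le C\frac sd\,U^{-1}.
\]
The set $\{|y(\theta)|\le Y\}$ consists of two arcs of length at most $Cs/d\le CU^{-3}$, and on them $|y'(\theta)|\ge cd/s$. Let $I$ be one of these arcs, and suppose that it contains some $\theta^*\notin\mathcal X$. By (2) we may replace $h_\theta$ by $h_{\theta^*}$ on $I$, with an error $C/U$. A change of variables and (3) then give
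\[
\int_I|h_\theta(y(\theta))|\,d\theta\le C\frac sd\Big(U^{-1}+\int_{-Y}^Y|h_{\theta^*}(y)|\,dy\Big)\le C\frac sd\,U^{-c_0}.
\]
In all cases, therefore,
\[
\int_{S^1\setminus\mathcal X}|\langle\mu_v,\mu_{v'}\rangle_{R,\theta}|\,d\theta\le CU^{-c_0}\,\frac{r_vr_{v'}}d .
\]
By \eqref{eq:count}, the sum of $r_vr_{v'}/d$ over all far pairs is at most $C\log R$. Adding the three contributions proves the proposition.
\end{proof}

\begin{cor}[Renewal inequality]\label{cor:renewal}
For $R>R'\ge2$ there is a function $\err\ge0$ with $\int\err\,d\theta\le CR'^{-c}$ such that
\[
\bE(R,\theta)\ge\sum_{w\in\W(R'/R)}r_w\bE(r_wR,\theta_w)-\err(\theta).
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:orth} to the single letters. By \eqref{eq:cov} and the concavity of $\min(\cdot,1)$,
\[
\bE(R,\theta)\ge\sum_jr_j\bE(r_jR,\theta_j)-\min(X(\theta),1),
\]
and the last term has integral at most $CR^{-c}$. Iterate this at every word $u$ with $r_u>R'/R$, including the empty word. Since $\m$ is invariant under $O(2)$, the total error has integral at most $C\sum_ur_u(r_uR)^{-c}$. The words with $r_u$ in a given dyadic interval have $\sum r_u\le C$. Hence this sum is at most $CR'^{-c}$.
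\end{proof}

\subsection{Main result 1: energy over many scales}

Both main results use the following hypothesis.

\begin{assumption}\label{ass}
One of these conditions holds.
\begin{itemize}
\item[(A)] $A_1=\dots=A_L$.
\item[(B)] The group generated by $g_1,\dots,g_L$ contains a rotation through an angle $2\pi\alpha$ such that $\dist(k\alpha,\Z)\ge ck^{-\kappa}$ for some $c,\kappa>0$ and all integers $k\ge1$.
\end{itemize}
\end{assumption}

Almost every $\alpha$ has the property in (B). By Baker's theorem \cite[Theorem 3.1]{Bak75}, (B) also holds whenever the $g_j$ have algebraic entries and generate an infinite group.

\begin{thm}[Energy over many scales]\label{thm:energy}
Under Assumption \ref{ass} there is a constant $C_*$ with the following property. Let $K$ be sufficiently large, let $M\ge K^{C_*}$ be an integer, and let $K^{C_*}\le T\le e^{\sqrt M}$. Put $R_n=q^{-n}T$. Then
\[
\m\Big\{\theta:\frac1M\sum_{n=1}^ME(R_n,\theta)<K^{-C_*}\Big\}\le K^{-2}.
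\]
\end{thm}

The next two subsections treat (B) and (A) in turn.

\subsection{The extended shift and the proof under (B)}

Let $G$ be the closure of the group generated by the $g_j$. As in \cite{BZ11}, consider the map
\[
(\omega_1\omega_2\dots,\,g)\mapsto(\omega_2\omega_3\dots,\,g_{\omega_1}^{-1}g)
\]
on $\{1,\dots,L\}^{\mathbb N}\times G$, with the product of the Bernoulli measure $(r_j)$ and Haar measure. It is ergodic \cite[Proposition 5.1]{Gra95}. Along an orbit starting at $g=\mathrm{id}$, the direction $g\theta$ runs through $\theta_{\omega_1},\theta_{\omega_1\omega_2},\dots$. Averaging over $\omega$ leads to the operator
\[
Pv(\theta)=\sum_jr_jv(\theta_j),\qquad P^kv(\theta)=\sum_{|w|=k}r_wv(\theta_w).
\]
We need its ergodic theorem with a rate.

\begin{lem}\label{lem:ergodic}
Assume \textup{(B)}. Let $v:S^1\to[0,1]$ be $\Lambda$-Lipschitz. For all integers $k_1\ge0$ and $k,D\ge1$,
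\[
\Big\|\frac1k\sum_{i=k_1}^{k_1+k-1}P^iv-\int v\,d\theta\Big\|_{L^2(\m)}\le C\Big(\frac\Lambda D+\frac{D^{2\kappa}}k\Big).
\]
\end{lem}

\begin{proof}
The operator $P$ is a contraction on $L^2(\m)$. It preserves the space of trigonometric polynomials of degree at most $D$ and mean zero. Let $u$ belong to this space and let $g$ be the rotation in (B). Then $\|u\circ g-u\|\ge cD^{-\kappa}\|u\|$. Since $g$ is a fixed product of the $g_j^{\pm1}$,
\[
\|u\circ g-u\|^2\le C\sum_jr_j\|u\circ g_j^{-1}-u\|^2=2C\operatorname{Re}\langle u-Pu,u\rangle .
\]
So $\|(I-P)^{-1}\|\le CD^{2\kappa}$ on this space, and the sum of the $P^i$ telescopes. The part of $v$ of degree greater than $D$ has norm at most $C\Lambda/D$.
\end{proof}

Put
\[
v_Q(\theta)=\min\Big(1,\int_Q^{2Q}|\hmu(t\theta)|^2dt\Big).
\]
This function is $CQ^2$-Lipschitz. By the choice of $\chi$,
\begin{equation}\label{eq:window}
\bE(R,\cdot)\ge v_Q\qquad(r_*Q\le R\le Q).
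\end{equation}

\begin{lem}\label{lem:positive}
There is a $c_1>0$ such that for every large $R$ some $Q\in[R/2,CR]$ satisfies $\int v_Q\,d\theta\ge c_1$.
\end{lem}

\begin{proof}
We have $\sum_k\int v_{2^k}\,d\theta=\infty$. Otherwise $\pi_\theta\mu$ would have an $L^2$ density for almost all $\theta$, whereas almost all projections of $F$ are null sets. By Corollary \ref{cor:renewal} and \eqref{eq:window},
\[
\int\bE(R,\theta)\,d\theta\ge\int v_{2^k}\,d\theta-C2^{-ck}\qquad(R>2^k).
\]
Because the series diverges, the right side is positive for some $k$. So $\int\bE(R,\theta)\,d\theta$ is bounded below for large $R$. It remains to note that $\bE(R,\cdot)$ is at most the sum of a bounded number of functions $v_{2^jR}$ with $-1\le j\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy} under \textup{(B)}]
Let $C_1$ be a large constant. By Lemma \ref{lem:positive}, choose $Q$ comparable to $K^{C_1}$ such that $v=v_Q$ has integral at least $c_1$. We take $C_*$ so large that $T\ge Q$ and $M\ge Q^{6\kappa+1}$. Put $\ell_n=Q/R_n$. By Corollary \ref{cor:renewal} and \eqref{eq:window},
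\[
\sum_{n=1}^M\bE(R_n,\theta)\ge\sum_{n=1}^M\sum_{w\in\W(\ell_n)}r_wv(\theta_w)-\err(\theta),\qquad\int\err\,d\theta\le CMQ^{-c}.
\]
Since $\ell_{n+1}=q\ell_n$, every word with $\ell_M<r_w\le\ell_1$ belongs to some $\W(\ell_n)$ with $1\le n\le M$. This includes all words whose length lies between $C\log T$ and $cM$. As $\log T\le\sqrt M$, the double sum is at least $\sum P^iv(\theta)$, taken over an interval of at least $cM/2$ integers $i$.

By Lemma \ref{lem:ergodic} with $D=\lceil Q^3\rceil$, the average of these $P^iv$ differs from $\int v\,d\theta$ by at most $C/Q$ in $L^2(\m)$. Markov's inequality now shows that $\frac1M\sum_n\bE(R_n,\theta)$ exceeds a positive constant outside a set of measure $CQ^{-c}$. If $C_1$ is large, this measure is at most $K^{-2}$.
\end{proof}

\subsection{Riesz products and the proof under (A)}

Now $A_j=A=g/L$ for all $j$, where $g\in O(2)$. Put $B=A^{\mathsf T}$ and
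\[
\phi(\zeta)=\frac1L\sum_j\e(-\zeta\cdot b_j),\qquad\text{so that}\qquad\hmu(\zeta)=\prod_{i\ge0}\phi(B^i\zeta).
\]
For $n\ge0$ define the Riesz product
\[
\sigma_n(\zeta)=L^n\prod_{i=1}^n|\phi(B^{-i}\zeta)|^2=L^{-n}\sum_{|w|=|w'|=n}\e\big(\zeta\cdot(z_w-z_{w'})\big),\qquad z_w=A^{-n}b_w .
\]
Then
\begin{equation}\label{eq:split}
|\hmu(B^{-n}\zeta)|^2=L^{-n}\sigma_n(\zeta)\,|\hmu(\zeta)|^2 .
\end{equation}
For any point $x$ of the open set, $z_w-z_{w'}=A^{-n}(S_wx-S_{w'}x)$. Hence the $L^n$ points $z_w$ are $c$-separated. By \eqref{eq:count}, a disc of radius $d\ge1$ contains at most $Cd$ of them. Separation and a smooth majorant give the usual large sieve bound
\begin{equation}\label{eq:sieve}
\int_D\sigma_n\le C\qquad\text{for every disc $D$ of radius }1 .
\end{equation}
We also use Nazarov's form of Tur\'an's lemma.

\begin{fact}[\cite{Naz93}]\label{fact:turan}
Let $p\ne0$ be a linear combination of at most $L$ functions $\e(at)$ with $a\in\R$, and let $I$ be an interval. For all $u>0$,
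\[
\big|\{t\in I:|p(t)|\le u\sup\nolimits_I|p|\}\big|\le C|I|\,u^{1/(L-1)},
\]
where $C$ depends only on $L$.
\end{fact}

The first step shows that, in the plane, $\sigma_n$ does not concentrate near the zeros of $\phi$.

\begin{lem}\label{lem:curves}
There is a $c_2>0$ such that for all $n,i\ge0$, all discs $D$ of radius $1$ and all $0<u\le1$,
\[
\int_{D\cap\{|\phi|\le u\}}\sigma_n(B^{-i}\zeta)\,d\zeta\le Cu^{c_2}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:sieve} it suffices to consider $u=\eta^L$ with $\eta=L^{-k}$, $k\ge1$. Let $\Delta$ run through the squares of the grid $\eta\Z^2$ which meet $D$. They lie in the concentric disc $3D$. Put $m_\Delta=\int_\Delta\sigma_n\circ B^{-i}$. We prove two claims:
\begin{equation}\label{eq:claims}
\sum_\Delta m_\Delta^2\le C\eta^{1+c},\qquad\#\big\{\Delta:\Delta\cap\{|\phi|\le u\}\ne\emptyset\big\}\le Ck^2/\eta .
\end{equation}
The lemma then follows by Cauchy--Schwarz.

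\emph{First claim.} The function $\sigma_j^2$ is nonnegative and has nonnegative Fourier coefficients. If $\psi\ge0$ is a bump with $\widehat\psi\ge0$, it follows that $\int\psi(\cdot-\zeta_0)\sigma_j^2\le\int\psi\sigma_j^2$ for every $\zeta_0$. Choose $\psi$ supported in a small disc $|\zeta|\le c$ on which $|\hmu|\ge1/2$. By \eqref{eq:split} and Lemma \ref{lem:flat}, every unit disc $D'$ satisfies
\begin{equation}\label{eq:sigma2}
\int_{D'}\sigma_j^2\le C\int_{|\zeta|\le c}\sigma_j^2\le C\int_{|\xi|\le L^j}|\hmu(\xi)|^4d\xi\le CL^{j(1-c)} .
\end{equation}
Let $j=\min(n,\max(k-i,0))$ and factor
\[
\sigma_n\circ B^{-i}=p\,p',\qquad p=\sigma_j\circ B^{-i},\qquad p'=\sigma_{n-j}\circ B^{-i-j}.
\]
Either $p'=1$ or $i+j\ge k$. Hence $\int_\Delta p'\le C\eta^2$ by \eqref{eq:sieve}, and $m_\Delta\le C\eta^2\sup_\Delta p$.

The frequencies of $p$ have size at most $C/\eta$. So $p$ is reproduced by convolution with a Schwartz kernel at scale $\eta$, and for a fixed point $\zeta_\Delta\in\Delta$,
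\[
\eta^2\sup_\Delta p^2\le C\int p(\zeta)^2\big(1+|\zeta-\zeta_\Delta|/\eta\big)^{-4}d\zeta .
\]
Sum over $\Delta$. The mean of $p^2$ over a unit disc is the mean of $\sigma_j^2$ over a disc of radius $L^i$. Thus \eqref{eq:sigma2} gives
\[
\sum_\Delta\eta^2\sup_\Delta p^2\le C\sup_{D'}\int_{D'}p^2\le C\eta^{-(1-c)},
\]
which proves the first claim.

\emph{Second claim.} Fix a unit vector $\tau$ for which the numbers $\tau\cdot b_j$ are distinct. The exponentials $\e(-t\tau\cdot b_j)$ are linearly independent on $[0,1]$, so $\sup|\phi|\ge c$ on every unit segment parallel to $\tau$. By Fact \ref{fact:turan} and Fubini's theorem, $3D\cap\{|\phi|\le2u\}$ has area at most $C\eta$. So this set contains at most $C/\eta$ of the squares.

Let $\Pi$ be a Taylor polynomial of $|\phi|^2$ with error at most $u^2$ on $3D$. Its degree can be taken at most $Ck$. Every further square which meets $\{|\phi|\le u\}$ contains a point with $\Pi\le2u^2$ and a point with $\Pi>3u^2$. It therefore meets the algebraic curve $\{\Pi=2u^2\}$. This curve has at most $Ck^2$ connected components. It contains at most $Ck$ grid lines and meets every other grid line in at most $Ck$ points. Hence it meets at most $C(k^2+k/\eta)$ of the squares.
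\end{proof}

The second step transfers this information from the plane to most rays.

\begin{prop}\label{prop:rays}
There is a constant $C_0$ such that for all large $Q$ and all integers $0\le n\le Q^{1/4}$,
\[
\m\{\theta:E(L^nQ,\theta)<Q^{-C_0}\}\le CQ^{-1/2}.
\]
\end{prop}

\begin{proof}
Define the ray average $\A_\theta(f)=Q^{-1}\int\chi(t/Q)f(t\theta)\,dt$. By \eqref{eq:split},
\[
E(L^nQ,g^n\theta)=Q\,\A_\theta(\sigma_n|\hmu|^2),
\]
so we estimate the right side. Since $\widehat\chi$ decays rapidly,
\begin{equation}\label{eq:ray}
\int\big|\A_\theta(\e(\zeta\cdot y))\big|\,d\theta\le\frac C{Q|y|}\qquad(y\ne0).
\end{equation}
The separation and counting properties of the $z_w$ give, for $y\in\R^2$ and $Y\ge1$,
\begin{equation}\label{eq:zsum}
\sum_{|w|=n}\min\big(Y,|z_w-y|^{-1}\big)\le C(Y+n).
\end{equation}
In particular, with $\chi_0=\int\chi>0$,
\begin{equation}\label{eq:mass}
\int|\A_\theta(\sigma_n)-\chi_0|\,d\theta\le C(1+n)/Q .
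\end{equation}

Fix $\beta>0$ with $2\beta<\min(c_2,1/(L-1))$. Put
\[
\rho=Q^{-1/(16L+40)},\qquad H=(|\phi|^2+\rho^2)^{-\beta},\qquad H_i=H\circ B^i .
\]
The function $H$ is obtained by evaluating a smooth function on the torus $(\R/\Z)^L$ at $(\zeta\cdot b_j)_j$. The derivatives of that function up to order $L+1$ are at most $C\rho^{-2L-4}$. Hence
\[
H_i(\zeta)=\sum_yc_y\e(\zeta\cdot y)\qquad\text{with}\qquad\sum_y|c_y|\le C\rho^{-2L-4}.
\]

Let $\psi_Y$ be the normalized indicator function of the disc $B(0,Y)$. Then $|1-\widehat{\psi_Y}(y)|\le C\min(Y|y|,1)$. Expand $H_i\sigma_n$ into exponentials and use \eqref{eq:ray} and \eqref{eq:zsum}. For $1\le Y\le1/\rho$ we obtain
\begin{equation}\label{eq:thicken}
\int\big|\A_\theta(H_i\sigma_n)-\A_\theta\big((H_i\sigma_n)*\psi_Y\big)\big|\,d\theta\le C\rho^{-2L-4}\,\frac{Y+n}Q\le CQ^{-5/8}.
\end{equation}
For each $i$ we can choose such a $Y$ with $\A_\theta((H_i\sigma_n)*\psi_Y)\le C$ for all $\theta$.
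\begin{itemize}
\item If $L^i\le1/\rho$, take $Y=L^i$. Each value of the convolution is the mean of $H\cdot(\sigma_n\circ B^{-i})$ over a unit disc. This is at most $C$ by Lemma \ref{lem:curves}, since $2\beta<c_2$.
\item If $L^i>1/\rho$, take $Y=1$. On a unit disc $\phi\circ B^i$ varies by at most $C\rho$, so $H_i$ varies by a bounded factor. By \eqref{eq:sieve}, the convolution is at most $CH_i$. Apply Fact \ref{fact:turan} to $t\mapsto\phi(tB^i\theta)$ on $[0,4Q/r_*]$, where its modulus has supremum $\phi(0)=1$. Since $2\beta<1/(L-1)$, this gives $\A_\theta(H_i)\le C$.
\end{itemize}

Choose an integer $1\le k\le C\log Q$ such that $|\hmu(B^k\zeta)|\ge1/2$ for $|\zeta|\le4Q/r_*$. By \eqref{eq:mass}, \eqref{eq:thicken} and Markov's inequality, all $\theta$ outside a set of measure $CQ^{-1/2}$ satisfy
\[
\A_\theta(\sigma_n)\ge\chi_0/2,\qquad\sum_{i<k}\A_\theta(H_i\sigma_n)\le Ck .
\]
Fix such a $\theta$. For a suitable constant $C'$, the set $Z=\{\sum_{i<k}H_i\le C'k\}$ then has $\A_\theta(1_Z\sigma_n)\ge\chi_0/4$.

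On $Z$ we have $H_i\le C'k<(2\rho^2)^{-\beta}$, as $Q$ is large. Hence $|\phi\circ B^i|\ge\rho$, and so $|\phi\circ B^i|^{-2\beta}\le2H_i$. The inequality of the arithmetic and geometric means gives
\[
\prod_{i<k}|\phi\circ B^i|^{-2\beta}\le(2C')^k\le Q^C\qquad\text{on }Z .
\]
Thus $|\hmu|^2\ge Q^{-C}$ on the part of $Z$ seen by $\A_\theta$, and $\A_\theta(\sigma_n|\hmu|^2)\ge Q^{-C}\chi_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy} under \textup{(A)}]
Here $R_n=L^nT$. Choose $Q\in[K^5,LK^5]$ such that $T/Q$ is a power of $L$. Put $R'=L^{n_0}Q$, where $n_0\le C\log Q$ is so large that the error bound in Corollary \ref{cor:renewal} is at most $Q^{-C_0-1}$. If $C_*$ is large, then $T\ge R'$, and $R_n=L^jR'$ with $j\ge1$. The corollary gives
\[
\bE(R_n,\theta)\ge\bE(R',g^{-j}\theta)-\err(\theta),\qquad\int\err\,d\theta\le Q^{-C_0-1}.
\]
By Proposition \ref{prop:rays} and Markov's inequality, for every $n$,
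\[
\m\{\theta:E(R_n,\theta)<Q^{-C_0}/2\}\le CQ^{-1/2}\le CK^{-5/2}.
\]
So, outside a set of measure $2CK^{-5/2}\le K^{-2}$, at least half of the indices $n\le M$ have $E(R_n,\theta)\ge Q^{-C_0}/2$. The theorem follows on enlarging $C_*$.
\end{proof}

\subsection{Main result 2: the power law}

Fix a closed disc $J\supset F(1)$ with $S_jJ\subset J$ for all $j$. The sets $J_N=\bigcup_{|w|=N}S_wJ$ decrease, and $F(r_*^N)\subset J_N$.

\begin{thm}[Power law]\label{thm:power}
Let $F\subset\R^2$ be a self-similar set of similarity dimension one which satisfies the open set condition and does not lie in a line. Suppose that Assumption \ref{ass} holds. Then there are $p>0$ and $C$ such that
\[
\Fav(J_N)\le CN^{-p}\quad(N\ge1),\qquad\Fav(F(\ep))\le C\Big(\log\frac1\ep\Big)^{-p}\quad(0<\ep\le\tfrac12).
\]
\end{thm}

\begin{proof}
Let $K$ be large. Put $M=\lceil K^{C_*+2}\rceil$ and $T=M^{C_2}$, with $C_2$ from Proposition \ref{prop:upper} below. Let $N\ge T^2$, and suppose that $\Fav(J_N)\ge2/K$. Since $c/K>K^{-2}$, that proposition and Theorem \ref{thm:energy} give a direction $\theta$ with
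\[
K^2\le MK^{-C_*}\le\sum_{n=1}^ME(R_n,\theta)\le CK ,
\]
which is impossible. So $\Fav(J_N)<2/K$ whenever $N\ge K^C$ and $K$ is large. This is the first bound, and the second follows from $F(r_*^N)\subset J_N$.
\end{proof}

It remains to show that long projections have little energy. Assumption \ref{ass} is not needed for this.

\begin{prop}\label{prop:upper}
There is a constant $C_2\ge8$ with the following property. Let $K$ be large, let $M\ge K$ be an integer, and put $T=M^{C_2}$ and $R_n=q^{-n}T$. If $N\ge T^2$ and $\Fav(J_N)\ge2/K$, then
\[
\m\Big\{\theta:\sum_{n=1}^ME(R_n,\theta)\le CK\Big\}\ge\frac cK .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a generation with almost no overlap.} Put $\delta=1/R_M$. The words of $\W(\delta)$ have length at most some $M'\le CM$. The numbers $\Fav(J_j)$ decrease, so there is a $j\le N$ with
\[
\eta:=\Fav(J_j)-\Fav(J_{j+M'})\le CM/N .
\]
Put $a(\theta)=|\pi_\theta J_j|$. Since $a\le C$ and $\int a\,d\theta\ge2/K$, the set $\Theta=\{a\ge1/K\}$ has measure at least $c/K$.

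For $v\in\W(\delta)$ let $Z_v=\pi_\theta S_vJ_j$. Then $|Z_v|=r_va(\theta_v)$. The function $a'(\theta)=\sum_v|Z_v|$ has the same integral as $a$. Both $a$ and $|\bigcup_vZ_v|\le a'$ are at least $|\pi_\theta J_{j+M'}|$. Therefore the overlap $o(\theta)=a'(\theta)-|\bigcup_vZ_v|$ has integral at most $\eta$, and $\int|a-a'|\,d\theta\le2\eta$. It follows that
\[
\Gamma(\theta):=\sum_vr_v\big(a(\theta_v)-a(\theta)\big)^2\qquad\text{satisfies}\qquad\int\Gamma\,d\theta=2\int a(a-a')\,d\theta\le C\eta .
\]

\emph{Step 2: most of $\mu$ has a bounded projection.} Let $\theta\in\Theta$. Choose disjoint sets $Z_v'\subset Z_v$ with the same union as the $Z_v$, so that $\sum_v|Z_v\setminus Z_v'|=o(\theta)$. Put
\[
\mathcal V=\{v\in\W(\delta):|Z_v'|\ge r_v/(4K)\},\qquad\nu=\sum_{v\in\mathcal V}\mu_v .
\]
The set $Z_v$ contains $\pi_\theta F_v$ and has diameter at most $C\delta$. Disjointness of the $Z_v'$ thus gives
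\begin{equation}\label{eq:bounded}
\pi_\theta\nu(I)\le CK|I|\qquad\text{for all intervals with }|I|\ge\delta .
\end{equation}
If $v\notin\mathcal V$, then $a(\theta_v)<1/(2K)$ or $|Z_v\setminus Z'_v|\ge r_v/(4K)$. So $\mu-\nu$ has mass at most $4K^2\Gamma(\theta)+4Ko(\theta)$. After removing from $\Theta$ a set of measure $K^{-2}$, this mass is at most
\[
\epsilon:=CK^4M/N .
\]

Let $X_n$ be the function of Proposition \ref{prop:orth} for the section $\W(q^n)$ and the frequency $R_n$. Since $\log R_n\le CM$,
\[
\m\Big\{\sum_{n=1}^MX_n\ge1\Big\}\le CM^{2L+1}T^{-c}\le K^{-2},
\]
provided $C_2$ is large. We remove this set as well. What remains of $\Theta$ still has measure at least $c/K$. Fix $\theta$ in it.

\emph{Step 3: the rest of $\mu$ has little energy.} Let $1\le n\le M$, and write $\|\cdot\|_n=\|\cdot\|_{R_n,\theta}$. Call $w\in\W(q^n)$ \emph{full} if its descendants in $\mathcal V$ have total mass at least $r_w/2$. Write $\mu=\mu'+\mu''$, where $\mu'$ is the sum of $\mu_w$ over the full words. Then $\mu''$ has mass at most $2\epsilon$. As $\|\mu_w\|_n^2\le CR_nr_w^2\le CTr_w$, expanding the square gives
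\[
\|\mu''\|_n^2\le CT\epsilon+X_n(\theta).
\]
By \eqref{eq:bounded} and the definition of full words, $\pi_\theta\mu'(I)\le CK|I|$ whenever $|I|\ge q^n$. The signed measure $\mu'-\nu$ has total variation at most $3\epsilon$. So \eqref{eq:L2} gives
\[
\|\mu'-\nu\|_n^2\le CKT\epsilon .
\]
The functions $\chi(\cdot/R_n)$ have bounded overlap and are supported in $[0,C/\delta]$. Hence \eqref{eq:L2} and \eqref{eq:bounded} give $\sum_n\|\nu\|_n^2\le CK$. From $\mu=\nu+(\mu'-\nu)+\mu''$ we conclude that
\[
\sum_{n=1}^ME(R_n,\theta)\le CK+CMKT\epsilon+3\sum_{n=1}^MX_n(\theta)\le CK ,
\]
because $MKT\epsilon\le CM^7T/N\le C$.
\end{proof}

\section{Examples}

Identify $\R^2$ with $\mathbb C$. For $L\ge3$ the maps
\[
S_j(z)=\frac zL+\Big(1-\frac1L\Big)\e(j/L),\qquad j=1,\dots,L,
\]
send the open unit disc to disjoint subdiscs, and they satisfy (A). The cases $L=3$ and $L=4$ are the one-dimensional gasket and the four-corner set, for which power laws were proved in \cite{BV10,NPV10}. Theorem \ref{thm:power} gives a power law for every $L$, starting with the pentagon. It continues to apply if $z/L$ is replaced by $\lambda z$, for any $\lambda$ of modulus $1/L$.

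Next, let $\mathcal D_1,\mathcal D_2\subset\{0,\dots,L-1\}$ have at least two elements each, with $|\mathcal D_1||\mathcal D_2|=L$. Let $F$ be the product of the two Cantor sets with these digits in base $L$. The open unit square verifies the open set condition, and (A) holds. So all these rational product sets obey a power law. The restrictions on the sizes of the digit sets and on the zeros of their mask polynomials in \cite{LZ10,BLV14,LM22} are not needed.

Finally, consider a one-dimensional relative of the modified gasket in \cite{BZ11}, generated by
\[
S_j(z)=\frac z4+\frac34\,\e(j/3)\quad(j=1,2,3),\qquad S_4(z)=\e(\alpha)\,\frac z4 .
\]
The four images of the unit disc are disjoint. The power law holds for $\alpha=0$ by (A). By (B) it holds for every irrational $\alpha$ which is not a Liouville number, and it persists if the ratios are changed slightly with their sum kept equal to one. For $\alpha=1/5$, or for a Liouville number $\alpha$, neither condition holds. Corollary \ref{cor:renewal} and Proposition \ref{prop:upper} remain valid for these sets, but we have not proved the lower bound of Theorem \ref{thm:energy} for them.

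\end{document}
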